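\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cN}{\mathcal N}
\newcommand{\e}{\epsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Almost periodicity of reflectionless Jacobi matrices: necessity of the Widom condition and of the Direct Cauchy Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $E\subset\R$ be an arbitrary essentially closed compact set. We prove that all reflectionless Jacobi matrices with spectrum $E$ are almost periodic if and only if $\bar\C\setminus E$ is a Widom domain in which the Direct Cauchy Theorem holds. Volberg and Yuditskii obtained this criterion under three hypotheses, all of which are removed here. We also find all shift invariant measures for every Widom set, and show that their uniqueness theorem fails without the Widom condition.
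\end{abstract}

\section{Introduction}

\subsection{Reflectionless matrices. Setting of the problem}

We consider bounded Jacobi matrices in $\ell^2(\Z)$,
$$
Je_n=p_ne_{n-1}+q_ne_n+p_{n+1}e_{n+1},\qquad p_n>0,\quad q_n\in\R .
$$
The shift $TJ$ has coefficients $p_{n+1},q_{n+1}$. The matrix $J$ is \emph{almost periodic} if $\{T^nJ\}_{n\in\Z}$ is precompact in the operator norm. Unless the norm is mentioned, sets of matrices carry the topology of pointwise convergence of coefficients.

Throughout, $E=[b_0,a_0]\setminus\bigcup_{j\ge1}(a_j,b_j)$ is compact and \emph{essentially closed}: $|E\cap I|>0$ for every open interval $I$ meeting $E$. Every absolutely continuous spectrum has this property. The intervals $(a_j,b_j)$ are the \emph{gaps}. Let $J_+$, $J_-$ be the restrictions of $J$ to $n\ge0$ and $n\le-1$, and put $r_+(z)=\langle(J_+-z)^{-1}e_0,e_0\rangle$, $r_-(z)=\langle(J_--z)^{-1}e_{-1},e_{-1}\rangle$. The matrix is \emph{reflectionless} on a set $B$ if
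\begin{equation}\label{refl}
1/r_+(x+i0)=\overline{p_0^2r_-(x+i0)}\quad\text{for a.e. }x\in B .
\end{equation}
The class $J(E)$ consists of the matrices with spectrum $E$ that are reflectionless on $E$. It is compact and shift invariant.

Let $\Omega=\bar\C\setminus E$, and let $G$ and $\omega$ be its Green function and harmonic measure with pole at infinity. Put
$$
h_j=\sup_{(a_j,b_j)}G,\qquad \omega_j=\omega([b_j,a_0]).
$$
The domain is \emph{of Widom type} if it is Dirichlet regular and $\sum h_j<\infty$. In this case $\omega$ is equivalent to Lebesgue measure on $E$. The \emph{Direct Cauchy Theorem} (DCT) holds in a Widom domain if Cauchy's formula represents every function of the Smirnov class of $\Omega$ that vanishes at infinity and has Lebesgue integrable boundary values on both sides of $E$. We call real numbers \emph{independent} if no nontrivial finite integer combination of them is an integer.

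Sodin and Yuditskii \cite{SY} proved that in a Widom domain with DCT every $J\in J(E)$ is almost periodic. The Kotani--Last conjecture, that ergodicity and absolutely continuous spectrum already force almost periodicity, was disproved by Avila \cite{A} and by Volberg and Yuditskii. The latter proved the following; see \cite{DY} for the continuum version.

\begin{theorem}[Volberg, Yuditskii \cite{VY}]\label{thVY}
Assume that
\begin{itemize}
\item[(i)] all matrices in $J(E)$ have purely absolutely continuous spectrum;
\item[(ii)] $\Omega$ is of Widom type;
\item[(iii)] the frequencies $\omega_j$ are independent.
\end{itemize}
Then $J(E)$ carries exactly one shift invariant probability measure. If DCT holds, every $J\in J(E)$ is almost periodic, and if it fails, none is.
\end{theorem}

Hypothesis (i) can fail for Widom sets \cite{NVY,Li}. Hypothesis (iii) fails for every limit periodic matrix with a gap whose density of states is $\omega$. Hypothesis (ii) is described in \cite{VY} as probably technical, but the Hardy spaces used there require it, and it fails for some almost Mathieu spectra \cite{ALSZ}. The problem is to find what is true without these hypotheses.

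A parallel problem has been studied for Chebyshev polynomials. Christiansen, Simon, Yuditskii and Zinchenko \cite{CSYZ} derived the Widom condition and DCT from the behavior of Chebyshev norms, assuming (iii). Alpan and Zinchenko \cite{AZ} recently showed, without (iii), that a regular real set with bounded Widom factors is of Widom type.

\subsection{Main results}

Our main result is the full converse of the Sodin--Yuditskii theorem.

\begin{theorem}\label{thA}
For every essentially closed compact set $E\subset\R$ the following are equivalent:
\begin{itemize}
\item[(a)] every $J\in J(E)$ is almost periodic;
\item[(b)] $J(E)$ is compact in the operator norm;
\item[(c)] $\Omega$ is of Widom type and DCT holds in $\Omega$.
\end{itemize}
\end{theorem}

With independent frequencies a single matrix suffices. The \emph{gap labels} of an almost periodic $J\in J(E)$ are the masses $\rho_j$ that its density of states gives to the intervals $[b_j,a_0]$.

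\begin{theorem}\label{thB}
If $J(E)$ contains an almost periodic matrix with independent gap labels, then $\Omega$ is of Widom type and DCT holds.

In particular, assume {\rm(iii)} and that $\omega$ is absolutely continuous; the latter follows from either {\rm(i)} or {\rm(ii)}. Then, unless $\Omega$ is a Widom domain with DCT, no $J\in J(E)$ is almost periodic.
\end{theorem}

We turn to invariant measures. Let $\Gamma^*$ be the character group of the fundamental group of $\Omega$. It is a product of circles, one for each gap. Put $\mu=(e^{-2\pi i\omega_j})_j\in\Gamma^*$.

\begin{theorem}\label{thC}
Let $\Omega$ be any Widom domain and $\pi:J(E)\to\Gamma^*$ the generalized Abel map.
\begin{itemize}
\item[(a)] The map $m\mapsto\pi_*m$ is a bijection between the shift invariant probability measures on $J(E)$ and the $\mu$-invariant probability measures on $\Gamma^*$. For each such $m$, the map $\pi$ is an isomorphism modulo null sets, and $m$-almost every $J$ has purely absolutely continuous spectrum.
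\item[(b)] The invariant measure is unique if and only if {\rm(iii)} holds.
\item[(c)] Every $J\in J(E)$ is almost periodic in the sense of Weyl. More precisely, for $\delta>0$ there are $N$ and a relatively dense set of $l\in\Z$ such that
$$
\frac1N\sum_{n=n_0+1}^{n_0+N}\bigl(|p_{n+l}-p_n|+|q_{n+l}-q_n|\bigr)<\delta
\quad\text{for all } n_0\in\Z,\ J\in J(E).
$$
\end{itemize}
\end{theorem}

For the uniqueness of the measure, the Widom condition cannot be dropped.

\begin{theorem}\label{thD}
There is a set $E$ satisfying {\rm(i)} and {\rm(iii)} for which $J(E)$ carries more than one shift invariant probability measure.
\end{theorem}

\begin{remark}
Let $E$ be the spectrum of the almost Mathieu operator, $p_n=1$, $q_n=2\lambda\cos(2\pi n\tau+\phi)$, with $0<\lambda<1$ and $\tau$ irrational. The Lyapunov exponent vanishes on $E$ \cite{BJ} and the density of states is absolutely continuous \cite{AD}. So $\omega$ is absolutely continuous, and by Kotani theory the operator lies in $J(E)$. Let $\beta=\limsup_{n\to\infty}-\frac1n\log\operatorname{dist}(n\tau,\Z)$. For $\lambda>e^{-\beta/3}$ the Widom condition fails \cite[Theorem 3]{ALSZ}. By Theorem \ref{thA}, the isospectral class of such an operator contains matrices that are not almost periodic. In particular, independence cannot be omitted from Theorem \ref{thB}. We do not decide whether this mixed behavior can also occur for Widom sets.
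\end{remark}

The proofs rest on one operation: moving a Dirichlet eigenvalue $x$ from the left half-line to the right one. We show that this changes the number of states above a fixed gap, on average, by at least a constant times $G(x)$. Almost periodicity bounds the total change, which gives $\sum h_j<\infty$. The same operation gives a mean value identity for reproducing kernels, Theorem \ref{thmean}. It implies that $\pi$ is almost everywhere one to one for \emph{every} invariant measure, and from this we obtain DCT. For the Haar measure the exceptional set was shown to be null in \cite[Section 6]{VY} by a different method.

\begin{remark}
Almost periodicity properties on Widom sets without DCT are also studied, in the continuum, by Damanik, Li and Strungaru \cite{DLS}. We claim no priority for the observation that a weaker almost periodicity can survive. The point of Theorem \ref{thC}(c) is that it needs neither (i) nor (iii).
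\end{remark}

\section{Divisors. Transfer of a point mass}

\subsection{Spectral data}

Write $R_{m,n}(z)=\langle(J-z)^{-1}e_n,e_m\rangle$. For $z$ off the spectrum, let $u^\pm(z)$ be nonzero solutions of $Ju=zu$ that are square summable at $\pm\infty$. With $[f,g]_n=p_{n+1}(f_{n+1}g_n-f_ng_{n+1})$ we have
\begin{equation}\label{green}
R_{n,m}=\frac{u_n^+u_m^-}{[u^+,u^-]},\qquad n\ge m .
\end{equation}
Let $J_>$ be the restriction of $J$ to $n\ge1$. Let $\sigma_+$ be the spectral measure of $J_>$ and the vector $p_1e_1$, and $\sigma_-$ that of $J_-$ and $p_0e_{-1}$. Then
\begin{equation}\label{sigma}
-p_1\frac{u_1^+}{u_0^+}=\int\frac{d\sigma_+(t)}{t-z},\qquad
-\frac1{R_{0,0}}=z-q_0+\int\frac{d\sigma(t)}{t-z},\quad \sigma=\sigma_++\sigma_- .
\end{equation}
We use the following standard facts \cite{Rem,PR11}, \cite[Section 3]{VY}. None of them needs the Widom condition.

\smallskip\noindent
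(A) For $J\in J(E)$ there are unique $x_j\in[a_j,b_j]$, depending continuously on $J$, with
\begin{equation}\label{prod}
R_{0,0}(z)=\frac{-1}{\sqrt{(z-a_0)(z-b_0)}}\prod_j\frac{z-x_j}{\sqrt{(z-a_j)(z-b_j)}}.
\end{equation}
The absolutely continuous parts of $\sigma_\pm$ are equal, with density positive a.e.\ on $E$. Off $E$, the measure $\sigma$ consists of atoms at those $x_j$ that are interior to their gaps. Each of these atoms belongs entirely to $\sigma_+$ (then $\e_j=1$) or entirely to $\sigma_-$ (then $\e_j=-1$).

\smallskip\noindent
(B) Conversely, take any $x_j\in[a_j,b_j]$ and define $q_0,\sigma$ by \eqref{prod} and \eqref{sigma}. Every splitting $\sigma=\sigma_++\sigma_-$ as in (A) comes from a unique $J\in J(E)$, which depends continuously on $\sigma_\pm$ in the weak topology.

\smallskip\noindent
(C) If $|B|>0$, the matrices that are reflectionless on $B$ and have spectrum in a given compact set form a compact shift invariant set.

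\smallskip
The collection $\{(x_j,\e_j)\}$ is the \emph{divisor} of $J$; the sign is ignored when $x_j$ is an endpoint. For $x\in(a_j,b_j)$,
\begin{equation}\label{dir}
(x_j,\e_j)=(x,\pm1)\iff u_0^\pm(x)=0 .
\end{equation}
We write $J^\flat$ for the image of $J$ under $n\mapsto-n$. This exchanges $\sigma_+$ and $\sigma_-$, so it preserves $J(E)$ and reverses all signs $\e_j$. Also $(TJ)^\flat=T^{-1}J^\flat$.

\begin{lemma}\label{lnosing}
Suppose that finitely many $x_j$ are interior to their gaps and that $x_j=a_j$ for all other $j$. Then $\sigma$ has no singular part on $E$. Hence such a divisor determines $J$.
\end{lemma}

\begin{proof}
First let all $x_j=a_j$. By \eqref{prod}, the function $F=-1/((z-a_0)R_{0,0})$ has argument in $[-\pi/2,0]$ in the upper half-plane. So $-F^2$ has nonnegative imaginary part, and by Kolmogorov's theorem $F(\cdot+i\eta)$ is bounded in $L^{3/2}_{\rm loc}$ as $\eta\downarrow0$. In the general case $1/R_{0,0}$ is multiplied by finitely many factors $(z-a_j)/(z-x_j)$, which are bounded near $E$. Thus $1/R_{0,0}(\cdot+i\eta)$ is bounded in $L^{3/2}$ near $E$, and $\sigma$ is absolutely continuous there.
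\end{proof}

\subsection{Moving one atom}

Let $P_n$ be the orthonormal polynomials of $\sigma_+$ and $K_n(t,x)=\sum_{m<n}P_m(t)P_m(x)$. The polynomial $P_n$ corresponds to the vector $e_{n+1}$, and its leading coefficient is $(p_1\cdots p_{n+1})^{-1}$. Formulas \eqref{uv} below are the classical ones for adding a point mass.

\begin{lemma}\label{lflip}
Let $J\in J(E)$ have $x=x_j\in(a_j,b_j)$ and $\e_j=-1$. Let $J'\in J(E)$ be obtained by moving the atom $w\delta_x$ from $\sigma_-$ to $\sigma_+$, and mark its data by primes. With $\Lambda_n=1+wK_n(x,x)$,
\begin{equation}\label{uv}
K_n'(t,t)=K_n(t,t)-\frac{wK_n(t,x)^2}{\Lambda_n},\qquad
\Bigl(\frac{p_1'\cdots p_n'}{p_1\cdots p_n}\Bigr)^2=\frac{\Lambda_n}{\Lambda_{n-1}} .
\end{equation}
Moreover $\liminf\frac1n\log\Lambda_n\ge2G(x)$. If $(p_1\cdots p_n)^{1/n}\to\capa E$, then $\frac1n\log\Lambda_n\to2G(x)$.
\end{lemma}

\begin{proof}
The Gram matrix of $P_0,\dots,P_{n-1}$ in $L^2(\sigma_+')$ is $I+waa^*$, where $a=(P_m(x))_{m<n}$. Its inverse is $I-waa^*/\Lambda_n$ and its determinant is $\Lambda_n$. This gives \eqref{uv}.

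The support of $\sigma_+$ omits $x$ and differs from $E$ by a countable set, so its Green function is $G$. Hence $G(x)$ is the supremum of $(\deg Q)^{-1}\log|Q(x)|$ over nonconstant polynomials with $|Q|\le1$ on this support. For such $Q$ and $l\deg Q<n$ we have $K_n(x,x)\ge|Q(x)|^{2l}/\sigma_+(\R)$, which proves the lower bound. The last hypothesis says that $\sigma_+$ is regular in the sense of Stahl and Totik. Then $\limsup|P_n(x)|^{1/n}\le e^{G(x)}$ by \cite[Chapter 3]{ST}, which gives the upper bound.
\end{proof}

\subsection{The density of states}

The next lemma is known; compare \cite{Si,NVY}.

\begin{lemma}\label{ldos}
Condition {\rm(i)} implies that $\omega$ is absolutely continuous. If $\omega$ is absolutely continuous, it is the density of states of every shift invariant probability measure on $J(E)$.
\end{lemma}

\begin{proof}
The Cauchy transform of $\omega$ is purely imaginary a.e.\ on $E$ \cite[Theorem 1.1]{NVY}, so it has the form \eqref{prod}. By (B), $\omega$ is a spectral measure of some $J\in J(E)$. This proves the first claim.

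For the second we may assume that the measure $m$ is ergodic. Let $\varrho$ be its density of states. By the Thouless formula the Lyapunov exponent is
$$
L(z)=\int\log|z-t|\,d\varrho(t)-\int\log p_0\,dm\ge0 .
$$
So $L-G$ is a nonnegative harmonic function in $\Omega$. By the Ishii--Pastur theorem, $L=0$ a.e.\ on $E$. Fubini's theorem gives $0=\int L\,d\omega=\int G\,d\varrho+(L-G)(\infty)$. Hence $L=G$ in $\Omega$, and $\varrho=\omega$.
\end{proof}

\section{Rotation in a gap. Almost periodic matrices}

Lemmas \ref{lrot} and \ref{lap} are versions of the Johnson--Moser description of gap labels \cite{JM} and of Bohr's theorem on the argument of an almost periodic function. We prove them in the form we need.

For real $y$ off the spectrum choose $u^\pm(y)$ real, and put
$$
\varphi_y^\pm(J)=\frac{u_0^\pm(y)-iu_1^\pm(y)}{u_0^\pm(y)+iu_1^\pm(y)},\qquad
f_y(J)=\langle\one_{(y,\infty)}(J)e_1,e_1\rangle .
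$$
Thus $|\varphi^\pm_y|=1$, and $\varphi_y^\pm=-1$ exactly when $u_0^\pm(y)=0$.

\begin{lemma}\label{lrot}
Let $X$ be a compact shift invariant set of Jacobi matrices with spectra in a compact set $K$, and let $y\in\R\setminus K$. Then $f_y$ and $\varphi_y^\pm$ are continuous on $X$. For each sign there is a continuous $g:X\to\R$ such that $\Phi=\varphi_y^\pm e^{2\pi ig}$ satisfies
\begin{equation}\label{cob}
\Phi(TJ)=e^{2\pi if_y(J)}\Phi(J).
\end{equation}
\end{lemma}

\begin{proof}
The entries $R_{n,m}(z)$ are analytic in $z\notin K$ and jointly continuous in $(z,J)$. By \eqref{green}, near any $(z,J)$ we may take $u_n^+=R_{n,m}$, $n\ge0$, with $m=0$ or $m=-1$. The same applies to $u^-$. So $\varphi_y^\pm$ are continuous. Fix $y_0>\max(K\cup\{y\})$ and let $\gamma$ be the upper semicircle from $y_0$ to $y$. Then
\begin{equation}\label{proj}
f_y(J)=-\frac1\pi\im\int_\gamma R_{1,1}(z)\,dz ,
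\end{equation}
so $f_y$ is continuous.

Put $v_n=u_n^++iu_{n+1}^+$. It does not vanish on $\gamma$, because $\im(u^+_{n+1}/u^+_n)<0$ for $\im z>0$ and $u^+$ is a multiple of a real solution for real $z$. With a dot for $\partial_z$, set
$$
A(z,J)=\frac{[\dot u^+,u^-]_0}{[u^+,u^-]}-\frac{\dot v_0}{v_0}.
$$
This does not depend on the analytic normalization of $u^\pm$, so it is continuous on $\gamma\times X$. From $(J-z)\dot u^+=u^+$ we get $[\dot u^+,u^-]_1-[\dot u^+,u^-]_0=u_1^+u_1^-$. Therefore
$$
R_{1,1}(z)=\partial_z\log(v_1/v_0)+A(z,TJ)-A(z,J).
$$
Insert this in \eqref{proj} and put $g_0(J)=-\frac1\pi\im\int_\gamma A(z,J)\,dz$. We find that $(\varphi_y^+/\varphi^+_{y_0})e^{2\pi ig_0}$ satisfies \eqref{cob}.

The function $\varphi_{y_0}^+$ omits the value $-1$, since $y_0$ is not an eigenvalue of $J_>$. The function $\varphi^-_y/\varphi^+_y$ omits the value $1$, since $[u^+,u^-]\ne0$. So both have continuous logarithms, and the lemma follows.
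\end{proof}

The hull $X$ of an almost periodic $J\in J(E)$ is the closure of its orbit. It is a compact abelian group, written additively, on which $T$ is translation by an element $\tau$ that generates a dense subgroup. For $y\in(a_j,b_j)$ the label $\rho_j$ is the Haar integral of $f_y$. Put
\begin{equation}\label{count}
\cN_n(J)=\sum_{m=0}^{n-1}f_y(T^mJ)=\sum_{m=1}^n\langle\one_{(y,\infty)}(J)e_m,e_m\rangle .
\end{equation}

\begin{lemma}\label{lap}
Let $X$ be such a hull and $y\in(a_j,b_j)$. Then $\cN_n-n\rho_j$ is bounded on $X$, uniformly in $n$. Moreover, $X$ has a character $\chi_j$ with $\chi_j(\tau)=e^{2\pi i\rho_j}$, and $\varphi_y^\pm=\chi_je^{2\pi ig^\pm}$ with continuous real functions $g^\pm$.
\end{lemma}

\begin{proof}
Write $f=f_y$ and take $\Phi$ from Lemma \ref{lrot}. There is a neighborhood $U$ of $0$ such that for $\eta\in U$ and all $\xi\in X$
$$
|f(\xi+\eta)-f(\xi)|<\tfrac14,\qquad \Phi(\xi+\eta)=e^{2\pi id_\eta(\xi)}\Phi(\xi),\quad|d_\eta(\xi)|<\tfrac14 .
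$$
By \eqref{cob}, the number $f(\xi+\eta)-f(\xi)-d_\eta(\xi+\tau)+d_\eta(\xi)$ is an integer, hence zero. Summing along the orbit gives $|\cN_n(\xi+\eta)-\cN_n(\xi)|\le\frac12$. Also $|\cN_n(\xi+m\tau)-\cN_n(\xi)|\le|m|$, and finitely many sets $U+m\tau$ cover $X$. So the oscillation of $\cN_n$ on $X$ is bounded uniformly in $n$. Its integral is $n\rho_j$, which proves the first claim.

By the Gottschalk--Hedlund theorem, $f-\rho_j=g_1\circ T-g_1$ with $g_1$ continuous and real. Then $\Phi e^{-2\pi ig_1}$ is a continuous eigenfunction of $T$ with eigenvalue $e^{2\pi i\rho_j}$, so it is a constant multiple of a character.
\end{proof}

\begin{lemma}\label{lonto}
If the labels $\rho_j$ are independent, then every divisor is the divisor of some element of the hull $X$.
\end{lemma}

\begin{proof}
Fix $N$, and points $y_j\in(a_j,b_j)$ and signs $\e_j$ for $j\le N$. By independence, $\chi_1,\dots,\chi_N$ freely generate a subgroup of the dual group $\widehat X$. Since $\R^N$ is divisible, there is a homomorphism $\Xi:\widehat X\to\R^N$ sending $\chi_j$ to the $j$-th basis vector. Define a continuous map $\iota:\R^N\to X$ by $\chi(\iota(t))=e^{2\pi i\,\Xi(\chi)\cdot t}$. By Lemma \ref{lap},
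$$
\varphi_{y_j}^{\e_j}(\iota(t))=e^{2\pi i(t_j+g_j(t))},\qquad j\le N,
$$
with bounded continuous $g_j$. By Brouwer's theorem, the system $t_j=\frac12-g_j(t)$ has a solution. By \eqref{dir}, the divisor of $\iota(t)$ contains $(y_j,\e_j)$ for all $j\le N$.

Given a divisor $\{(x_j,\e_j)\}$, apply this with $y_j=x_j$ for interior $x_j$, and with $y_j\to x_j$ as $N\to\infty$ for the others. By (A) and the continuity of $\varphi^\pm_y$, any limit point in $X$ of the resulting matrices has the given divisor.
\end{proof}

\section{The Widom condition is necessary}

Assume that $E$ has a gap and fix $y\in(a_1,b_1)$. Let $J_1(E)$ be the compact set of those $J\in J(E)$ for which $x_1=a_1$. Besides \eqref{count}, consider the half-line count
$$
\cN_n^+(J)=\sum_{m=1}^n\langle\one_{(y,\infty)}(J_>)e_m,e_m\rangle=\int_{(y,\infty)}K_n(t,t)\,d\sigma_+(t).
$$

\begin{lemma}\label{lgram}
There are $C_0,\kappa_0>0$, depending only on $E$ and $y$, with the following properties. If $J\in J_1(E)$, then $|\cN_n(J)-\cN_n^+(J)|\le C_0$ for all $n$. For all $n\ge n_0(J)$ and real $\xi,\eta$,
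\begin{equation}\label{gram}
\int_{(y,\infty)}(\xi P_{n-1}+\eta P_n)^2\,d\sigma_+\ge\kappa_0(\xi^2+\eta^2).
\end{equation}
\end{lemma}

\begin{proof}
For $l,m\ge1$, the $(l,m)$ entries of $(J-z)^{-1}$ and $(J_>-z)^{-1}$ differ by $R_{l,0}R_{0,m}/R_{0,0}$. So the entries of $\one_{(y,\infty)}(J)$ and $\one_{(y,\infty)}(J_>)$ differ by
$$
d_{l,m}=-\frac1{2\pi i}\oint\frac{R_{l,0}R_{0,m}}{R_{0,0}}\,dz ,
$$
where the contour is the circle with diameter $[y,a_0+1]$. Since $x_1=a_1$, the function $R_{0,0}$ has no zero on this circle, and by compactness $|R_{0,0}|$ is bounded below there uniformly on $J_1(E)$. Also $\sum_m|R_{m,0}(z)|^2\le\operatorname{dist}(z,E)^{-2}$. Hence $\sum_m|d_{m,m}|\le C_0$, and $d_{l,m}\to0$ as $l,m\to\infty$.

It remains to show that the $2\times2$ blocks of $\one_{(y,\infty)}(J)$ at adjacent sites are uniformly positive definite on $J(E)$. By shift invariance, continuity and compactness, it is enough to check positive definiteness for each $J$ at the sites $-1,0$. The corresponding block of the resolvent is the inverse of
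$$
\begin{bmatrix}1/r_-&p_0\\p_0&1/r_+\end{bmatrix}.
$$
By (A), this matrix has negative definite imaginary part a.e.\ on $E$. So the matrix spectral density is positive definite a.e.\ on $E$. Since $|E\cap(y,\infty)|>0$, we are done.
\end{proof}

Let $\mathcal L$ be the set of indices of the gaps that lie to the left of $(a_1,b_1)$.

\begin{lemma}[Main Lemma]\label{lmain}
There is $\kappa=\kappa(E,y)>0$ with the following property. Let $I\subset\mathcal L$ be finite, and let $J\in J_1(E)$ have $x_j\in(a_j,b_j)$ and $\e_j=-1$ for $j\in I$. Let $J^I$ be obtained by moving the atoms at these $x_j$ to $\sigma_+$. Suppose that for some $\rho,\rho',C$ and all $n$,
$$
|\cN_n(J)-n\rho|\le C,\qquad|\cN_n(J^I)-n\rho'|\le C .
$$
Then $\sum_{j\in I}G(x_j)\le(C+C_0)/\kappa$.
\end{lemma}

\begin{proof}
First move one atom, at $x<y$, as in Lemma \ref{lflip}. By \eqref{uv},
$$
\cN_n^+(J)-\cN_n^+(J')=\frac w{\Lambda_n}\int_{(y,\infty)}K_n(t,x)^2\,d\sigma_+(t).
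$$
This lies in $[0,1]$, since the integral over the whole line equals $K_n(x,x)$. By the Christoffel--Darboux formula,
$$
K_n(t,x)=p_{n+1}\frac{P_n(x)P_{n-1}(t)-P_{n-1}(x)P_n(t)}{x-t}.
$$
Put $\kappa=\kappa_0(a_0-b_0)^{-2}\min_{J(E)}p_0^2$. For large $n$, \eqref{gram} gives
$$
\cN_n^+(J)-\cN_n^+(J')\ge\kappa\frac{wP_n(x)^2}{\Lambda_n}
=\kappa\Bigl(\frac{\Lambda_{n+1}}{\Lambda_n}-1\Bigr)\ge\kappa\log\frac{\Lambda_{n+1}}{\Lambda_n}.
$$
By Lemma \ref{lflip}, the Ces\`aro means of the left side have lower limit at least $2\kappa G(x)$.

Now move the atoms one at a time. All intermediate matrices lie in $J_1(E)$, so the same $\kappa$ serves at each step. For $D_n=\cN^+_n(J)-\cN_n^+(J^I)$ we obtain
$$
0\le D_n\le\#I,\qquad\liminf_{N\to\infty}\frac1N\sum_{n=1}^ND_n\ge2\kappa\sum_{j\in I}G(x_j).
$$
The first relation and Lemma \ref{lgram} force $\rho=\rho'$. Hence $D_n\le2(C+C_0)$, and the second relation gives the claim.
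\end{proof}

\begin{lemma}\label{lreg}
If $\sum h_j<\infty$, then $\Omega$ is Dirichlet regular.
\end{lemma}

\begin{proof}
Extend $G$ to a subharmonic function on $\C$. It vanishes on $E$ outside a polar set, and regularity means that it vanishes on all of $E$. Suppose $G(x)>0$ for some $x\in E$. Since $x$ is not isolated, $E$ accumulates at $x$ from one side, say the right. A short interval $(x,x+r)\subset[b_0,a_0]$ then meets only gaps with $h_j<G(x)/2$. So $G\le G(x)/2$ on this interval outside a polar set. An interval with a polar set removed is not thin at its endpoint, and we have a contradiction.
\end{proof}

\begin{theorem}\label{thW}
The domain $\Omega$ is of Widom type in each of the following cases:
\begin{itemize}
\item[(1)] every $J\in J(E)$ is almost periodic;
\item[(2)] some $J\in J(E)$ is almost periodic with independent gap labels.
\end{itemize}
\end{theorem}

\begin{proof}
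We may assume that there are infinitely many gaps. Choose $y_j\in(a_j,b_j)$ with $G(y_j)\ge h_j/2$. Changing the signs of all $q_n$ maps $J(E)$ onto $J(-E)$ and preserves both hypotheses. By this symmetry and Lemma \ref{lreg}, it suffices to prove $\sum_{j\in\mathcal L}G(y_j)<\infty$.

(1) Put $x_j=y_j$ for $j\in\mathcal L$ and $x_j=a_j$ otherwise. For $\e\in\{\pm1\}^{\mathcal L}$, define $J_\e\in J_1(E)$ by giving half of $\sigma|_E$ to each of $\sigma_\pm$ and distributing the atoms in the gaps according to $\e$. By (B), $J_\e$ depends continuously on $\e$. Thus the sets
$$
Y_C=\{\e:\ |\cN_{n+m}(J_\e)-\cN_n(J_\e)-\cN_m(J_\e)|\le C\ \text{ for all }n,m\ge1\},\quad C\in\mathbb N,
$$
are closed. By Lemma \ref{lap} they cover $\{\pm1\}^{\mathcal L}$. By Baire's theorem, some $Y_C$ contains all sequences with prescribed values on a finite set $\mathcal L_0$.

For $\e\in Y_C$, the sequence $\cN_n(J_\e)+C$ is subadditive and $\cN_n(J_\e)-C$ is superadditive. So $|\cN_n(J_\e)-n\rho(\e)|\le C$ for some $\rho(\e)$. The Main Lemma now gives $\sum_{j\in I}G(y_j)\le(C+C_0)/\kappa$ for every finite $I\subset\mathcal L\setminus\mathcal L_0$.

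(2) Let $X$ be the hull, and let $C$ be the bound from Lemma \ref{lap}. For finite $I\subset\mathcal L$, put $x_j=y_j$ for $j\in I$ and $x_j=a_j$ otherwise. By Lemma \ref{lnosing}, the choices ``all signs $-1$'' and ``all signs $+1$'' determine unique matrices $J$ and $J^I$. By Lemma \ref{lonto}, both lie in $X$. The Main Lemma again gives a bound independent of $I$.
\end{proof}

\section{Hardy spaces and the Abel map}

In this section and the next, $\Omega$ is of Widom type. Neither (i) nor (iii) is assumed.

\subsection{Known facts}

Let $\fz:\mathbb D\to\Omega$ be the universal covering, with $\fz(0)=\infty$ and covering group $\Gamma$. Let $b$ be the Blaschke product with $-\log|b|=G\circ\fz$, normalized by $(\fz b)(0)=\capa E$. Its character is $\mu$. For $x$ in a gap, let $b_x$ be the Blaschke product with zeros $\fz^{-1}(x)$ and $b_x(0)=e^{-G(x)}$. For $x\in E$ put $b_x=1$. Let $c_j\in(a_j,b_j)$ be the critical points of $G$, and let $\nu$ be the character of $\Delta=\prod b_{c_j}$. Thus $\log\Delta(0)=-\sum h_j$.

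For $\alpha\in\Gamma^*$ put $\hat H^2(\alpha)=\{f\in H^2:f\circ\gamma=\alpha(\gamma)f,\ \gamma\in\Gamma\}$ and
$$
\hat k(\alpha)=\max\{|f(0)|^2:\ f\in\hat H^2(\alpha),\ \|f\|\le1\},\qquad
\check k(\alpha)=\frac{\Delta(0)^2}{\hat k(\nu\alpha^{-1})}.
$$
The unique extremal function that is positive at $0$ is the normalized reproducing kernel $\hat e^\alpha$. By weak compactness of the unit ball of $H^2$, the function $\hat k$ is upper semicontinuous. We quote three facts from \cite[Sections 2 and 4]{VY}, where (i) and (iii) are not used for them.

\smallskip\noindent
(H1) We have $\Delta(0)^2\le\check k\le\hat k\le1$, and DCT holds if and only if $\check k\equiv\hat k$.

In \cite{VY}, $\check k(\alpha)$ is the extremal value for a subspace $\check H^2(\alpha)\subset\hat H^2(\alpha)$, and DCT is equivalent to the equality of these spaces for all $\alpha$. If $\check k\equiv\hat k$, the extremal functions of the two spaces coincide. Then both spaces have the orthonormal basis $\{b^n\hat e^{\alpha\mu^{-n}}\}_{n\ge0}$, so they are equal.

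\smallskip\noindent
(H2) (Sodin, Yuditskii \cite{SY}.) Let $F$ be meromorphic in $\Omega$ with $\im F/\im z>0$, and let its poles satisfy the Blaschke condition. Then $F\circ\fz$ is an outer function times a ratio of Blaschke products.

\smallskip\noindent
(H3) For $J\in J(E)$ put $W(z)=\prod_j\frac{z-x_j}{z-c_j}$. Then $W\,d\omega$ is the absolutely continuous part of the measure of $R_{0,0}$, and $\Delta\,(W\circ\fz)/\prod b_{x_j}$ is outer. The function
\begin{equation}\label{eJ}
e^J=\prod_{\e_j=1}b_{x_j}\cdot\Bigl(\frac{\Delta\cdot W\circ\fz}{\prod_jb_{x_j}}\Bigr)^{1/2},\qquad e^J(0)>0,
\end{equation}
is character automorphic. For each $\alpha$ there is $\hat J(\alpha)\in J(E)$ with $e^{\hat J(\alpha)}=\hat e^\alpha$.

\smallskip
The \emph{Abel map} $\pi(J)$ is the character of $e^J$. It is onto, and it depends only on the divisor of $J$. By \eqref{eJ},
\begin{equation}\label{s}
e^J(0)^2=\Delta(0)\exp s(J),\qquad s(J)=-\sum_j\e_jG(x_j).
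\end{equation}
Since $e^Je^{J^\flat}=\Delta\cdot W\circ\fz$, we have $\pi(J^\flat)=\nu\pi(J)^{-1}$; also $s(J^\flat)=-s(J)$. So the matrix $\check J(\alpha)=\hat J(\nu\alpha^{-1})^\flat$ satisfies
\begin{equation}\label{check}
\pi(\check J(\alpha))=\alpha,\qquad e^{\check J(\alpha)}(0)^2=\check k(\alpha).
\end{equation}

\subsection{The Abel map in the presence of singular spectrum}

\begin{lemma}\label{label}
The maps $\pi$ and $s$ are continuous on $J(E)$, and
\begin{equation}\label{shift}
\frac{u_1^+}{u_0^+}\circ\fz=\frac{b\,e^{TJ}}{e^J}.
\end{equation}
Consequently $\pi(TJ)=\mu^{-1}\pi(J)$ and
\begin{equation}\label{pprod}
(p_1\cdots p_n)^2=(\capa E)^{2n}\exp\bigl(s(T^nJ)-s(J)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{sigma} and \eqref{dir}, the poles of $u_1^+/u_0^+$ are the points of the divisor of $J$ with sign $+1$. Its zeros are $\infty$ and the points of the divisor of $TJ$ with sign $+1$. All are simple. By (H2), the two sides of \eqref{shift} have the same inner factors. Reflectionlessness means that $u_1^-/u_0^-=\overline{u_1^+/u_0^+}$ a.e.\ on $E$. So $|u_1^+/u_0^+|^2=R_{1,1}/R_{0,0}$ there, by \eqref{green}. This is the ratio of the functions $W$ for $TJ$ and $J$, so the outer factors also agree. Both sides become positive at $0$ after multiplication by $\fz$. This proves \eqref{shift}. Comparing characters and leading terms at $0$ gives the two consequences.

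By (H3), $e^J$ is of Smirnov class, and
\begin{equation}\label{norm}
\|e^J\|^2=\int W\,d\omega\le1 .
\end{equation}
With $z=\fz(\zeta)$, and $G(z,x)$ the Green function with pole at $x$,
$$
2\log|e^J(\zeta)|=\log|W(z)|-\sum_jG(z,c_j)-\sum_j\e_jG(z,x_j).
$$
For $z$ near $\infty$, each term is continuous in $J$, by (A), \eqref{dir} and the regularity of $\Omega$. The series converge uniformly in $J$ by Harnack's inequality and the Widom condition. So if $J_n\to J$, then $|e^{J_n}|\to|e^J|$ near $0$. By \eqref{norm} and the normalization at $0$, it follows that $e^{J_n}\to e^J$ locally uniformly in $\mathbb D$. Hence the characters and the values at $0$ converge.
\end{proof}

Define the $\mu$-invariant Borel set
$$
\Theta=\{\alpha:\ \check k(\alpha\mu^n)<\hat k(\alpha\mu^n)\text{ for some }n\in\Z\}.
$$

\begin{lemma}\label{lfiber}
If $\alpha\notin\Theta$, then $\pi^{-1}(\alpha)$ consists of one matrix, and its spectrum is purely absolutely continuous. In particular, if DCT holds, $\pi$ is a homeomorphism.
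\end{lemma}

\begin{proof}
Let $\pi(J)=\alpha$. By \eqref{norm} applied to $J^\flat$,
$$
\Delta(0)^2/e^J(0)^2=e^{J^\flat}(0)^2\le\hat k(\nu\alpha^{-1}).
$$
That is, $e^J(0)^2\ge\check k(\alpha)=\hat k(\alpha)$. Together with \eqref{norm} this gives $e^J=\hat e^\alpha$. In the same way $e^{T^nJ}=\hat e^{\alpha\mu^{-n}}$ for all $n$. By \eqref{shift} and \eqref{sigma}, $\alpha$ determines the measure $\sigma_+$ of each $T^nJ$, and hence $J$. Finally, $\|e^{T^nJ}\|=1$ says that the spectral measure of $e_n$ has no singular part.
\end{proof}

\section{Shift invariant measures on $J(E)$. Necessity of DCT}

\subsection{A mean value identity}

\begin{theorem}\label{thmean}
For every $\mu$-invariant probability measure $\lambda$ on $\Gamma^*$,
$$
\int\log\hat k\,d\lambda=\int\log\check k\,d\lambda=-\sum_jh_j .
$$
In particular, $\lambda(\Theta)=0$.
\end{theorem}

\begin{proof}
\emph{Finitely many gaps.} Here DCT holds, so $\pi$ is a homeomorphism, and $\log\hat k(\pi(J))=\log\Delta(0)+s(J)$ by \eqref{s}. The sequence $s(T^nJ)$ is almost periodic, so it has a mean $M(J)$, the same in both directions. It suffices to show that $M(J)=0$ for all $J$.

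Let $J,J'$ be as in Lemma \ref{lflip}. Then $s(J')-s(J)=-2G(x)$. By \eqref{uv} and \eqref{pprod},
$$
s(T^nJ')-s(T^nJ)=-2G(x)+\log(\Lambda_n/\Lambda_{n-1}),\qquad n\ge1 .
$$
By \eqref{pprod} and the last claim of Lemma \ref{lflip}, the right side has mean zero. So moving an atom does not change $M$. For a finite gap set, \eqref{prod} shows that $\sigma$ has no singular part on $E$. Hence $J^\flat$ is obtained from $J$ by moving finitely many atoms, and $M(J^\flat)=M(J)$. On the other hand $s(T^nJ^\flat)=-s(T^{-n}J)$, so $M(J^\flat)=-M(J)$. Thus $M(J)=0$.

\emph{The general case.} We use the exhaustion of \cite[Section 7.1]{VY}. For $t>0$ different from all $h_j$, the domain $\Omega_t=\{G>t\}$ is conformally equivalent, with $\infty$ fixed, to the complement of finitely many intervals. Its Green function is $G-t$, whose critical values are the positive numbers among $h_j-t$.

The inclusion $\Omega_t\subset\Omega$ induces a continuous homomorphism $\alpha\mapsto\alpha_t$ of character groups. It sends $\mu$ to the corresponding character of $\Omega_t$, so it sends $\lambda$ to an invariant measure. The square of the $H^2$ norm of $f$ is the value at $\infty$ of the least harmonic majorant of $|f|^2$. So restriction to $\Omega_t$ does not increase the norm, and $\hat k(\alpha)\le\hat k_{\Omega_t}(\alpha_t)$. By the first part,
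$$
\int\log\hat k\,d\lambda\le-\sum_j\max(h_j-t,0).
$$
Letting $t\to0$, we get $\int\log\hat k\,d\lambda\le\log\Delta(0)$.

The image of $\lambda$ under $\alpha\mapsto\nu\alpha^{-1}$ is also invariant. The same inequality for this measure reads $\int\log\check k\,d\lambda\ge\log\Delta(0)$. Since $\check k\le\hat k$, both integrals equal $\log\Delta(0)$, and $\check k=\hat k$ holds $\lambda$-almost everywhere.
\end{proof}

\subsection{Proofs of the main theorems}

The next argument is the usual one for isomorphic extensions of group rotations; compare \cite{DG}.

\begin{lemma}\label{lweyl}
For $\delta>0$ there are $N_0$ and a neighborhood $U$ of the unit in $\Gamma^*$ such that
\begin{equation}\label{weyl}
\frac1N\sum_{n=1}^N\bigl(|p_n-p_n'|+|q_n-q_n'|\bigr)<\delta
\end{equation}
whenever $N\ge N_0$, $J,J'\in J(E)$ and $\pi(J)\pi(J')^{-1}\in U$. In particular, each fiber of $\pi$ contains at most one almost periodic matrix.
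\end{lemma}

\begin{proof}
Otherwise \eqref{weyl} fails for some $J_i,J_i',N_i$ with $N_i\to\infty$ and $\pi(J_i)\pi(J_i')^{-1}\to1$. Take a weak limit point of the uniform measures on the orbit segments $\{(T^nJ_i,T^nJ_i')\}_{n=1}^{N_i}$. It is invariant under $T\times T$ and is supported on $\{\pi(J)=\pi(J')\}$. The integral of $|p_0-p_0'|+|q_0-q_0'|$ against it is at least $\delta$. But its marginals are shift invariant, so by Theorem \ref{thmean} and Lemma \ref{lfiber} it is carried by the diagonal. This is a contradiction.

If $\pi(J)=\pi(J')$, the nonnegative sequence $|p_n-p_n'|+|q_n-q_n'|$ therefore has mean zero. If it is almost periodic, it vanishes identically.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thC}]
By Lemma \ref{lfiber}, $\pi$ maps $\pi^{-1}(\Gamma^*\setminus\Theta)$ bijectively onto $\Gamma^*\setminus\Theta$, and the inverse is continuous by compactness of $J(E)$. By Theorem \ref{thmean}, these two sets have full measure for all invariant measures. This and Lemma \ref{lfiber} give (a). A rotation of a compact group has a unique invariant measure exactly when its orbits are dense. By Kronecker's theorem this is (iii), which proves (b). For (c), apply \eqref{weyl} to $T^{n_0}J$ and $T^{n_0+l}J$. The set $\{l:\mu^l\in U\}$ is relatively dense.
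\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
Assume (a). By Theorem \ref{thW}, $\Omega$ is of Widom type. By Lemma \ref{lweyl}, $\pi$ is injective, so $\check J(\alpha)=\hat J(\alpha)$ for all $\alpha$. By \eqref{check}, $\check k\equiv\hat k$, and (H1) gives DCT.

The implication (c)$\Rightarrow$(b) is that of \cite{SY}. Indeed, $\pi$ is a homeomorphism, so the coefficients of $\pi^{-1}(\alpha)$ are the values at $\alpha\mu^{-n}$ of two uniformly continuous functions. Thus $\pi^{-1}$ is norm continuous. The implication (b)$\Rightarrow$(a) is immediate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
By Theorem \ref{thW}, $\Omega$ is of Widom type. Fix $\alpha$. By Lemma \ref{lonto}, the hull contains matrices with the same divisors as $\hat J(\alpha)$ and $\check J(\alpha)$. Both are almost periodic and lie in $\pi^{-1}(\alpha)$, so they coincide by Lemma \ref{lweyl}. Thus the two divisors are equal, and $\hat k(\alpha)=\check k(\alpha)$ by \eqref{s} and \eqref{check}. So DCT holds. The second assertion follows because $\rho_j=\omega_j$ by Lemma \ref{ldos}.
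\end{proof}

\section{Without the Widom condition the invariant measure need not be unique}

We prove Theorem \ref{thD} by periodic approximation. Slow deformations of periodic operators were used by Avila \cite{A}. Here we deform along a noncontractible loop in the isospectral torus, which changes one frequency slightly.

We use the standard theory of periodic matrices \cite{Te}. Let $J$ have period $\ell$ and spectrum $\Sigma$. Then $J\in J(\Sigma)$, and $J(\Sigma)$ is a torus of $\ell$-periodic matrices with a common discriminant, smoothly parametrized by the divisors. Their density of states is the harmonic measure $\omega_\Sigma$. For $y\notin\Sigma$ write $\omega_\Sigma(y)=\omega_\Sigma((y,\infty))$; this number lies in $\ell^{-1}\Z$.

Let $\Sigma^\delta$ be the closed $\delta$-neighborhood of $\Sigma$. Put $\psi(J)=q_0q_1(q_1-q_0)$, and for periodic $J$ let $\bar\psi(J)$ be the mean of $\psi$ over the orbit.

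\subsection{Changing one frequency}

\begin{lemma}\label{lstep}
Let $J$ be periodic with spectrum $\Sigma$. Fix a gap $(a_k,b_k)$ of $\Sigma$ and $\delta>0$. There is a matrix $J'$ with period $Q>1/\delta$ and spectrum $\Sigma'$ such that
\begin{itemize}
\item[(a)] $\Sigma'\subset\Sigma^\delta$;
\item[(b)] for $y\notin\Sigma^\delta$, the difference $\omega_{\Sigma'}(y)-\omega_\Sigma(y)$ is $\pm1/Q$ if $y\in(a_k,b_k)$, and is $0$ otherwise;
\item[(c)] $|\Sigma\setminus\Sigma'|<\delta$ and $|\bar\psi(J')-\bar\psi(J)|<\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $J^t$, $t\in\R/\Z$, be a smooth loop in $J(\Sigma)$ with $J^0=J$, along which $(x_k,\e_k)$ goes once around its circle and the rest of the divisor is fixed. Take integers $M,N$, and put $Q=(M+N)\ell$ and $t_i=\min(i/M,1)$. Define the $Q$-periodic matrix $J'$ by taking $(q_n,p_{n+1})$ from $J^{t_i}$ for $(i-1)\ell<n\le i\ell$, $1\le i\le M+N$.

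(a) Let $x\in\Sigma'$ and let $u$ be a solution of $J'u=xu$ with periodic modulus. Cut $u$ to a window of length $L$ and average over the position of the window. This gives a unit vector $v$, supported in some such window, with $\|(J'-x)v\|\le CL^{-1/2}$. On this window $J'$ differs from some $J^t$ by $O(L/M)$. So $\operatorname{dist}(x,\Sigma)\le C(L^{-1/2}+L/M)$, with $C$ independent of $L,M,N$. Thus (a) holds for large $M$ and all $N$.

(b) By (a), the difference is constant on each component of $\R\setminus\Sigma^\delta$ and vanishes on the unbounded ones. So we may take $y\in(a_j,b_j)$, with $y\ne x_j$ if $j\neq k$. Apply Lemma \ref{lrot}, with the sign $+$, to the compact set of matrices with spectrum in $\Sigma^\delta$ and all $p_n\ge\min_{J(\Sigma)}p_0$. The continuous function $\tilde f=\cN_\ell-\ell\omega_\Sigma(y)$ vanishes on $J(\Sigma)$, and $\Phi\circ T^\ell=e^{2\pi i\tilde f}\Phi$.

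As $M\to\infty$, the distance from $T^{i\ell}J'$ to $J^{t_i}$ tends to zero uniformly in $i$ and $N$. So all the numbers $\tilde f(T^{i\ell}J')$ are small, and for large $M$ the sum
$$
\sum_{i=0}^{M+N-1}\tilde f(T^{i\ell}J')=Q\bigl(\omega_{\Sigma'}(y)-\omega_\Sigma(y)\bigr)
$$
is the winding number of the loop $\Phi(J^t)$. This equals the winding number of $\varphi_y^+(J^t)$. If $j\ne k$, the latter loop omits $-1$ by \eqref{dir}. If $j=k$, it takes the value $-1$ exactly once. There it crosses $-1$, because $-p_1u_1^+/u_0^+=w/(x_k-y)+O(1)$ by \eqref{sigma}, with $w>0$. So the winding number is $0$ or $\pm1$ respectively.

(c) In the variables $(u_n,p_nu_{n-1})$, the transfer matrix over the $i$-th block is the monodromy matrix $A(t_i)$ of $J^{t_i}$ at the energy $x$. Its trace does not depend on $t_i$. For all but finitely many $x\in\Sigma$ we can write $A(t)=B(t)OB(t)^{-1}$. Here $B$ is a smooth loop in $SL(2,\R)$, and $O$ is the rotation by an angle $\vartheta(x)\notin\pi\Z$. The monodromy matrix of $J'$ is conjugate to $O^ND_M$, where
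$$
D_M=(OC_M)\cdots(OC_1),\qquad C_i=B(t_i)^{-1}B(t_{i-1})=I+\frac{Z(t_i)}M+\mathcal O(M^{-2}),
$$
and $Z$ is smooth and traceless.

Conjugation by $O$ rotates the plane of symmetric traceless matrices by the angle $2\vartheta\notin2\pi\Z$. So there is a smooth $Y(t)$ for which $O^{-1}YO-Y$ is the symmetric part of $Z$. Then
$$
(I+Y(t_i)/M)^{-1}\,OC_i\,(I+Y(t_{i-1})/M)
$$
is within $\mathcal O(M^{-2})$ of a rotation. Hence $\|D_M(x)\|\to1$ as $M\to\infty$.

Now $\operatorname{tr}(O^ND_M)=a_M(x)\cos(N\vartheta(x)+\beta_M(x))$ with $0\le a_M\le2\|D_M\|$. The function $\vartheta$ is piecewise smooth with nonvanishing derivative. By the Riemann--Lebesgue lemma, $N\vartheta(x)$ modulo $2\pi$ becomes uniformly distributed and independent of $x$ as $N\to\infty$. Therefore
$$
\lim_{N\to\infty}|\Sigma\setminus\Sigma'|=\frac2\pi\int_\Sigma\arccos\min\Bigl(1,\frac2{a_M(x)}\Bigr)dx .
$$
The right side tends to $0$ as $M\to\infty$. For fixed $M$ we also have $\bar\psi(J')\to\bar\psi(J)$ as $N\to\infty$. It remains to choose first $M$ and then $N$ large.
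\end{proof}

\subsection{Construction of the set}

\begin{proof}[Proof of Theorem \ref{thD}]
Start with the $3$-periodic matrix $J^{(0)}$ with $p_n=1$ and $(q_0,q_1,q_2)=(0,1,2)$. It is not constant, so its spectrum has a gap, and $\bar\psi(J^{(0)})=2/3$. We obtain $J^{(n+1)}$ from $J^{(n)}$ by Lemma \ref{lstep} with $\delta=\delta_n$. Let $\Sigma_n$ be the spectrum of $J^{(n)}$, and let $r_n$ be the smaller of $2^{-n}$ and the length of its shortest band. We require
$$
\delta_n\le r_n/10,\qquad\delta_{n+1}\le\delta_n/2,\qquad|\Sigma_n^{2\delta_n}\setminus\Sigma_n|\le2^{-n}.
$$
We also take $\delta_n$ so small that every gap of $\Sigma_n$ contains a point outside $\Sigma_n^{2\delta_n}$.

List all tuples $(y_1,\dots,y_d;n_1,\dots,n_d)$ with $d\ge1$, $y_i\in\mathbb Q$ and $n_i\in\Z\setminus\{0\}$, each infinitely often. At step $n$ consider the $n$-th tuple. If the $y_i$ do not lie in distinct gaps of $\Sigma_n$, use any gap in Lemma \ref{lstep}. If they do, use the gap containing $y_1$, and put $\xi_l=\sum_in_i\omega_{\Sigma_l}(y_i)$ for $l\ge n$. Take $\delta_n$ so small that $y_i\notin\Sigma_n^{2\delta_n}$ for all $i$ and $\xi_{n+1}=\xi_n\pm n_1/Q\notin\Z$. Then require $2\delta_{n+1}\sum|n_i|<\operatorname{dist}(\xi_{n+1},\Z)$. Since $|\xi_{l+1}-\xi_l|\le\delta_l\sum|n_i|$, we get
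\begin{equation}\label{xi}
\lim_{l\to\infty}\xi_l\notin\Z .
\end{equation}

The sets $\Sigma_n^{2\delta_n}$ decrease; let $E$ be their intersection. The sets $B_n=\bigcap_{l\ge n}\Sigma_l\subset E$ satisfy $|\Sigma_n\setminus B_n|\le2\delta_n$ and $|E\setminus B_n|\to0$. Each $x\in E$ is within $2\delta_n$ of a band of $\Sigma_n$, so
$$
|E\cap(x-r_n,x+r_n)|\ge r_n-4\delta_n\ge r_n/2 .
$$
Thus $E$ is essentially closed and has positive upper density at each of its points. By the theorem of Poltoratski and Remling \cite{PR09}, a measure whose Cauchy transform is purely imaginary a.e.\ on such a set has no singular part on it. So (i) holds.

Let $m$ be a weak limit point of the uniform measures on the orbits of $J^{(l)}$. For $l\ge n$ these matrices are reflectionless on $B_n$ and have spectrum in $\Sigma_n^{2\delta_n}$. By (C), $m$ is a shift invariant measure on $J(E)$. Its density of states is a weak limit point of the measures $\omega_{\Sigma_l}$, and by Lemma \ref{ldos} it equals $\omega$. Points lying in distinct gaps of $E$ lie in distinct gaps of $\Sigma_n$ for all large $n$. So \eqref{xi} gives (iii).

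Finally, $\int\psi\,dm\ge\frac23-2\delta_0>0$. The image $m^\flat$ of $m$ under $J\mapsto J^\flat$ is also a shift invariant measure on $J(E)$. Since $\psi(J^\flat)=-\psi(T^{-1}J)$, we have $\int\psi\,dm^\flat<0$. Hence $m^\flat\ne m$.
\end{proof}

\end{document}
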